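\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\makeatletter
\renewcommand{\theequation}{\thesection.\alph{equation}}
\@addtoreset{equation}{section}
\makeatother
\begin{document}
\title[Curvature tensors of constant length]{Einstein manifolds whose curvature tensor has constant length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a Riemannian Einstein metric whose curvature tensor has constant length is determined by finitely many derivatives of the curvature at one point, and that it continues analytically along every geodesic for infinite time. In each dimension, the non-flat germs of such metrics form, up to scale, a compact semi-algebraic set. No global hypothesis is made. The same results hold for curvature homogeneous K\"ahler metrics. We deduce that every locally harmonic manifold is locally isometric to a complete one, and that the Lichnerowicz conjecture holds in its local form when the scalar curvature is non-negative.
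\end{abstract}
\maketitle

\section{Introduction}\label{sect-1}

Let $\mathcal M=(M,g)$ be a connected manifold of dimension $m$ with a smooth metric. We denote the curvature tensor by $R$, the Ricci tensor by $\rho$, and the scalar curvature by $\tau$. One says that $\mathcal M$ is {\it $k$-curvature homogeneous} if the isomorphism type of $(T_PM,g,R,...,\nabla^kR)$ is independent of $P$, and {\it curvature homogeneous} if this holds for $k=0$. A {\it scalar Weyl invariant} is a linear combination of complete contractions of products of the tensors $\nabla^jR$. A Riemannian manifold is {\it harmonic} if, near each point, the volume density in normal coordinates is a function of the distance to that point. All of these notions are local.

A basic problem in this area is to decide how much freedom is left to a metric once its curvature is required to look the same everywhere. We recall some results in the Riemannian setting.

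\begin{theorem}\label{thm-1.1} Let $\mathcal M$ be a Riemannian manifold.
\begin{enumerate}
\item {\bf (Singer \cite{S60})} If $\mathcal M$ is $k$-curvature homogeneous with $k$ sufficiently large in terms of $m$, then $\mathcal M$ is locally homogeneous.
\item {\bf (Pr\"ufer, Tricerri, and Vanhecke \cite{PTV96})} If all scalar Weyl invariants are constant, then $\mathcal M$ is locally homogeneous, and these constants determine its local isometry type.
\item {\bf (Derdzinski \cite{D00})} If $m=4$ and $\mathcal M$ is Einstein and curvature homogeneous, then $\mathcal M$ is locally symmetric.
\item {\bf (Szab\'o \cite{Sz90})} If $\mathcal M$ is harmonic, compact, and simply connected, then $\mathcal M$ is a symmetric space of rank one.
\end{enumerate}
\end{theorem}

Curvature homogeneity alone is a weak condition: there are Riemannian examples which depend on arbitrary functions \cite{BKV96,KTV92}. Gromov raised the question of finite dimensionality on closed manifolds; see \cite{TV89}. In indefinite signature, even the Einstein equation does not remove the arbitrary functions. For every $k$, Gilkey and Nik\v cevi\'c \cite{GN05} constructed Ricci flat $k$-curvature homogeneous metrics of neutral signature which depend on an arbitrary function, although every scalar Weyl invariant is zero.

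We shall show that in Riemannian signature the Einstein equation and the constancy of the single invariant $|R|^2$ eliminate all arbitrary functions, in every dimension. On a closed manifold, finite dimensionality of the local moduli of Einstein metrics is a familiar consequence of ellipticity \cite{B87}. Our results concern arbitrary germs, and completeness, in the sense of unlimited analytic continuation, is part of the conclusion.

From now on all metrics are Riemannian. Let $\Delta=\sum_i\nabla^2_{e_i,e_i}$ and $(\mathring R\rho)_{ij}=\sum_{k,l}R_{iklj}\rho_{kl}$. For $a\in\mathbb R$, let $\mathcal E_{m,a}$ be the class of connected $m$ dimensional manifolds such that
\begin{equation}\label{eqn-1.a}
|R|=1,\qquad |\rho|\text{ is constant},\qquad \Delta\rho=a(\rho^2-\mathring R\rho)\,.
\end{equation}
Any non-zero constant value of $|R|$ can be scaled to $1$. Einstein metrics satisfy the last two conditions for every $a$. The last condition also holds with $a=2$ for K\"ahler metrics of constant scalar curvature, because the Ricci form is harmonic. By the Ricci identity, it holds with $a=1$ if $\rho$ is a Codazzi tensor and with $a=-2$ if $\rho$ is cyclic parallel.

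\begin{theorem}\label{thm-1.2}
There are positive constants $C$ and $r$ and an integer $k$, depending only on $(m,a)$, with the following properties. Let $\mathcal M\in\mathcal E_{m,a}$ and $P\in M$.
\begin{enumerate}
\item $|\nabla^jR|\le C^{j+1}j!$ for all $j\ge0$.
\item In normal coordinates at $P$, the germ of $g$ extends to a real analytic metric of class $\mathcal E_{m,a}$ on the ball of radius $r$.
\item Let $\tilde{\mathcal M}\in\mathcal E_{m,a}$. Any linear isometry $T_PM\to T_Q\tilde M$ which preserves $R,...,\nabla^kR$ is the differential of a local isometry.
\item There is a finite list of scalar Weyl invariants, depending only on $(m,a)$, whose values at the one point $P$ determine the germ of $\mathcal M$ at $P$ up to isometry. The set of values attained in $\mathcal E_{m,a}$ is compact and semi-algebraic. So is the set of values attained by the germs which in addition have any given combination of the following properties: Einstein, K\"ahler, curvature homogeneous, harmonic.
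\end{enumerate}
\end{theorem}

The radius in Assertion (2) does not depend on the size of $M$. The extension can therefore be repeated indefinitely along any geodesic. For locally homogeneous spaces, uniform balls of this kind are the geometric models of B\"ohm, Lafuente, and Simon \cite{BLS19}; in our setting no symmetry is available. The constants in Theorem \ref{thm-1.2} come from Noetherian arguments and are not explicit.

Theorem \ref{thm-1.2} has the following consequence for curvature homogeneous manifolds.

\begin{theorem}\label{thm-1.3} Fix $m$.
\begin{enumerate}
\item There is an integer $k$ so that a complete simply connected curvature homogeneous manifold which is Einstein or K\"ahler is determined, among such manifolds, by $(T_PM,g,R,...,\nabla^kR)$ at one point.
\item The algebraic curvature tensors of curvature homogeneous Einstein manifolds form a closed semi-algebraic cone. The same is true with ``K\"ahler'' in place of ``Einstein''.
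\end{enumerate}
\end{theorem}

The Lichnerowicz conjecture is a local statement: a harmonic manifold should be flat or locally symmetric of rank one. It is true for $m\le5$; see Nikolayevsky \cite{N05} and the references there. Damek and Ricci \cite{DR92} found counterexamples with $\tau<0$, and Heber \cite{H06} classified the simply connected homogeneous harmonic manifolds. For $\tau>0$, Theorem \ref{thm-1.1} (4) settles the complete case, but its proof uses global analysis and does not apply to a germ. Nor does unlimited continuation automatically produce a complete manifold, as Kowalski's locally homogeneous examples \cite{K90} show. We prove that it does so for harmonic manifolds.

\begin{theorem}\label{thm-1.4} Let $\mathcal M$ be a harmonic manifold, not assumed complete.
\begin{enumerate}
\item $\mathcal M$ is locally isometric to a complete simply connected harmonic manifold.
\item If $\tau\ge0$, then $\mathcal M$ is flat or is locally isometric to a compact symmetric space of rank one.
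\end{enumerate}
\end{theorem}

We do not decide whether a curvature homogeneous Einstein manifold must be locally homogeneous. The hypotheses of Theorem \ref{thm-1.2} alone do not force this:

\begin{theorem}\label{thm-1.5}
There is a complete Einstein metric on $\mathbb R^7$ with $|R|$ constant which is not curvature homogeneous on any open set.
\end{theorem}

The paper is organized as follows. In Section \ref{sect-2}, we apply the Laplacian repeatedly to $|R|^2$ and bound every derivative of $R$ pointwise. In Section \ref{sect-3}, we show that each of our manifolds satisfies one of finitely many systems of finite type. These systems have denominators. In Section \ref{sect-4}, we remove the denominators by resolution of singularities and prove Theorems \ref{thm-1.2} and \ref{thm-1.3}. Theorem \ref{thm-1.4} is proved in Section \ref{sect-5} and Theorem \ref{thm-1.5} in Section \ref{sect-6}.

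\section{A sequence of Bochner formulas}\label{sect-2}

Differentiating a constant length condition by means of the Laplacian is a classical device in the theory of minimal submanifolds; see Peng and Terng \cite{PT83} and Bryant \cite{Br85}. We need it to all orders.

In harmonic coordinates, the last condition in Equation (\ref{eqn-1.a}) is an analytic elliptic system for $g$ with principal part $-\frac12(g^{ij}\partial_i\partial_j)^2g_{pq}$. Hence every $\mathcal M\in\mathcal E_{m,a}$ is real analytic \cite{DK81,Mo58}.

Let $u:=(R,\nabla\rho)$. Regard its components $u^1,...,u^N$ as functions on the orthonormal frame bundle, and let $E_1,...,E_m$ be the standard horizontal vector fields. For a word $I=(i_1,...,i_j)$, set $u_I^b:=E_{i_1}\cdots E_{i_j}u^b$. These are the components of $\nabla^ju$, and $\Delta=\sum_iE_i^2$.

We also use the $u_I^b$ as independent variables. Let $\mathcal P$ be the real polynomial ring which they generate. The $E_i$ act on $\mathcal P$ as derivations, with $E_iu_I^b=u_{iI}^b$. Let $\mathcal I\subset\mathcal P$ be the ideal of polynomials which vanish on the frame bundle of every manifold in $\mathcal E_{m,a}$. Then $E_i\mathcal I\subset\mathcal I$.

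Let $\mathcal P_j$ be the subring generated by the $u_I^b$ with $|I|\le j$, and let $\mathcal P_{-1}\subset\mathcal P_0$ be generated by the components of $\rho$. For $j\ge0$, set
$$\mathcal L_j:=\mathcal P_{j-1}+\textstyle\sum_{b,\,|I|=j}\mathcal P_{j-1}u_I^b\,.$$
Thus $\mathcal L_j$ consists of the polynomials which are affine in the variables of order $j$.

\begin{lemma}\label{lem-2.1}\
\begin{enumerate}
\item For each $j\ge0$, there is $\ell_j\in\mathcal L_j$ with $|\nabla^ju|^2-\ell_j\in\mathcal I$.
\item Each coordinate $u_I^b$ is bounded on the set of real zeros of $\mathcal I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work modulo $\mathcal I$ and write $*$ for a universal bilinear contraction. Since $\nabla\rho$ is part of $u$, we have $E_i\mathcal P_{j-1}\subset\mathcal L_j$ for all $j\ge0$. By Equation (\ref{eqn-1.a}), the components of $\Delta\rho=R*\rho$ lie in $\mathcal L_0$.

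The second Bianchi identity expresses $\Delta R$ as a linear function of $\nabla^2\rho$ plus $R*R$. For any tensor $T$,
$$\Delta\nabla T=\nabla\Delta T+R*\nabla T+\nabla R*T\,.$$
Taking $T=\rho$ shows that $\Delta u^b\in\mathcal L_1$. Taking $T=\nabla^ju$ shows inductively that $\Delta u_I^b\in\mathcal L_{|I|+1}$. The Leibniz rule now gives $\Delta\mathcal P_{j-1}\subset\mathcal P_j$. If $f\in\mathcal P_{j-1}$ and $|I|=j$, then
$$\Delta(fu_I^b)=(\Delta f)u_I^b+2\textstyle\sum_i(E_if)u_{iI}^b+f\Delta u_I^b\in\mathcal L_{j+1}\,.$$
Consequently $\Delta\mathcal L_j\subset\mathcal L_{j+1}$.

As $|\rho|$ is constant, $|u|^2=1-\langle\rho,\Delta\rho\rangle\in\mathcal L_0$. If $|\nabla^ju|^2=\ell_j$, then
$$|\nabla^{j+1}u|^2=\tfrac12\Delta\ell_j-\textstyle\sum_{b,\,|I|=j}u_I^b\,\Delta u_I^b\in\mathcal L_{j+1}\,.$$
This proves Assertion (1).

The relation $|R|^2=1$ bounds $\rho$. If the generators of $\mathcal P_{j-1}$ are bounded, then Assertion (1) yields an inequality $|\nabla^ju|^2\le A|\nabla^ju|+B$. Assertion (2) follows by induction.
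\end{proof}

\section{A finite list of differential equations}\label{sect-3}

We call a prime ideal $\mathfrak p\subset\mathcal P$ {\it admissible} if $\mathcal I\subset\mathfrak p$, if $E_i\mathfrak p\subset\mathfrak p$ for all $i$, and if $\mathfrak p$ is real. The last condition means that $\sum f_l^2\in\mathfrak p$ implies $f_l\in\mathfrak p$ for all $l$. If $\mathcal M\in\mathcal E_{m,a}$, the polynomials which vanish on a connected component of its frame bundle form an admissible ideal; this ideal is prime by analyticity.

The idea of the next Lemma is that, at high order, the values of $\nabla^ju$ compatible with the lower derivatives fill out an affine space, while Lemma \ref{lem-2.1} confines them to a sphere. The first half of this is a form of generic involutivity, for which see Johnson \cite{J69} and Malgrange \cite{Ma05}. We give a direct proof.

\begin{lemma}\label{lem-3.1}
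Let $\mathfrak p$ be admissible. There exist $n\ge0$, $s\in\mathcal P_n\setminus\mathfrak p$, and $h_J^b\in\mathcal P_n$ so that
$$s\,u_J^b-h_J^b\in\mathfrak p\qquad\text{for all $b$ and all $|J|=n+1$}\,.$$
\end{lemma}

\begin{proof}
Let $\mathbb F$ be the fraction field of $\mathcal P/\mathfrak p$, and let $\mathbb F_j$ be the subfield generated by $\mathcal P_j$. By the Ricci identity, permuting the letters of $I$ changes $u_I^b$ by an element of $\mathcal P_{|I|-1}+\mathcal I$. We may therefore use only non-decreasing words, which we identify with multi-indices $\alpha$. Let $\mathcal Q_j:=\mathbb R[u_\alpha^b:|\alpha|\le j]$. For $f\in\mathcal Q_j$, we have
\begin{equation}\label{eqn-3.a}
E_if\equiv\sum_{b,\,|\alpha|=j}\frac{\partial f}{\partial u_\alpha^b}\,u_{\alpha+\epsilon_i}^b\quad\text{modulo }\mathcal Q_j+\mathcal I\,,
\end{equation}
where $\epsilon_i$ is the $i^{\text{th}}$ unit multi-index.

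Let $\{\mathbf e_b\}$ be the standard basis of the free module $\mathbb F[\xi_1,...,\xi_m]^N$. Define
$$\sigma_j(f):=\sum_{b,\,|\alpha|=j}\frac{\partial f}{\partial u_\alpha^b}\,\xi^\alpha\mathbf e_b\,,\qquad
\mathcal N_j:=\operatorname{Span}_{\mathbb F}\{\sigma_j(f):f\in\mathfrak p\cap\mathcal Q_j\}\,.$$
Equation (\ref{eqn-3.a}) shows that $\xi_i\mathcal N_j\subset\mathcal N_{j+1}$, so $\bigoplus_j\mathcal N_j$ is a graded submodule. It is finitely generated by Hilbert's basis theorem. Choose $n$ so that $\mathcal N_{n+1}=\sum_i\xi_i\mathcal N_n$.

Let $z\in\mathbb F^d$ be the vector of all $u_\alpha^b$ with $|\alpha|=n+1$, and let $c:=d-\dim_{\mathbb F}\mathcal N_{n+1}$. By Equation (\ref{eqn-3.a}), the relations $E_if\in\mathfrak p$, for $f\in\mathfrak p\cap\mathcal Q_n$, are affine equations for $z$ with coefficients in $\mathbb F_n$. Their linear parts span $\mathcal N_{n+1}$. Hence
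$$z=z_0+t_1z_1+...+t_cz_c\,,$$
where $z_l\in\mathbb F_n^d$, the vectors $z_1,...,z_c$ are linearly independent, and $\mathbb F_{n+1}=\mathbb F_n(t_1,...,t_c)$.

After clearing denominators, every polynomial relation for $z$ over $\mathbb F_n$ comes from $\mathfrak p\cap\mathcal Q_{n+1}$. The Jacobian of these relations at $z$ thus has rank $\dim\mathcal N_{n+1}$. Since the characteristic is zero, $\mathbb F_{n+1}$ has transcendence degree $c$ over $\mathbb F_n$. It follows that $t_1,...,t_c$ are algebraically independent over $\mathbb F_n$.

The relation $|\nabla^{n+1}u|^2=\ell_{n+1}$ is a quadratic equation for $z$ over $\mathbb F_n$. Its quadratic part is $\sum_{b,\alpha}\frac{(n+1)!}{\alpha!}(z_\alpha^b)^2$. If $c>0$, the coefficient of $t_1^2$ must vanish. Since $\mathfrak p$ is real, this forces $z_1=0$, which is false. Thus $c=0$ and $\mathbb F_{n+1}=\mathbb F_n$. We take $s$ to be a common denominator of the $u_J^b$.
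\end{proof}

\begin{lemma}\label{lem-3.2}
There is a finite list of systems $(n,s,h_J^b)$ with the following property. On each component of the frame bundle of each $\mathcal M\in\mathcal E_{m,a}$, one of these systems satisfies
\begin{equation}\label{eqn-3.b}
s\not\equiv0\qquad\text{and}\qquad s\,u_J^b\equiv h_J^b\quad\text{for all $b$ and all $|J|=n+1$}\,.
\end{equation}
\end{lemma}

\begin{proof}
Identify the subsets of $\mathcal P$ with the points of the compact product space $\{0,1\}^{\mathcal P}$. Admissibility is a conjunction of conditions each of which involves finitely many elements of $\mathcal P$. The admissible ideals therefore form a closed, and hence compact, subset. For a given system, the finitely many conditions $s\notin\mathfrak p$ and $su_J^b-h_J^b\in\mathfrak p$ define an open set. These open sets cover the admissible ideals by Lemma \ref{lem-3.1}. Choose a finite subcover.
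\end{proof}

\section{The space of germs}\label{sect-4}

The {\it jet} of a manifold at a frame is the sequence of all the values $u_I^b$ at that frame. Let $Y$ be the set of jets of all manifolds in $\mathcal E_{m,a}$ at all frames. We give sequences the product topology.

\begin{lemma}\label{lem-4.1}
There exist a compact real analytic manifold $Z$, possibly disconnected, analytic functions $f_I^b$ on $Z$, and a constant $C_0$ so that the map $f:=(f_I^b)$ has the following properties.
\begin{enumerate}
\item $|f_I^b|\le C_0^{|I|+1}|I|!$ on $Z$.
\item $Y\subset f(Z)$, and every point of $f(Z)$ is a zero of $\mathcal I$.
\item The projection of $f(Z)$ to any finite set of coordinates is semi-algebraic.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the systems of Lemma \ref{lem-3.2} one at a time and take the disjoint union of the resulting manifolds. Fix a system, and identify $\mathcal P_n$ with the polynomial functions on a Euclidean space $\mathbb R^D$. Consider all the components of frame bundles on which Equation (\ref{eqn-3.b}) holds. Let $S_0\subset\mathbb R^D$ be the set of values of $(u,...,\nabla^nu)$ at those of their points where $s\ne0$. Let $S$ be the real Zariski closure of $S_0$ with the set $\{s=0\}$ removed.

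Define derivations $D_i$ of $\mathcal P_n$ by
$$D_iu_I^b:=s\,u_{iI}^b\quad\text{if }|I|<n,\qquad D_iu_I^b:=h_{iI}^b\quad\text{if }|I|=n\,.$$
On the frame bundles under consideration, $E_i=s^{-1}D_i$ on $\mathcal P_n$. Therefore $u_I^b=q_I^b/s^{2|I|}$ there, where $q_\emptyset^b:=u^b$ and
$$q_{iI}^b:=s\,D_iq_I^b-2|I|\,q_I^b\,D_is\,.$$
Let $\|q\|$ be the sum of the absolute values of the coefficients of a polynomial $q$. The recursion shows that, for some constant $C_1$,
\begin{equation}\label{eqn-4.a}
\deg q_I^b\le C_1(|I|+1)\qquad\text{and}\qquad\|q_I^b\|\le C_1^{|I|+1}|I|!\,.
\end{equation}

For $x\in S$, set $y(x):=(q_I^b(x)/s(x)^{2|I|})$. If $x\in S_0$, then $y(x)$ is a zero of $\mathcal I$ whose coordinates of order at most $n$ are those of $x$. After clearing denominators these statements are polynomial identities, so they hold for all $x\in S$. By Lemma \ref{lem-2.1} (2), {\it each coordinate of $y$ is bounded on $S$}. In particular, the Euclidean closure $\bar S$ is a compact semi-algebraic set.

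We now use two consequences of Hironaka's theorem; see \cite[Theorem 0.1 and Corollary 4.9]{BM88}. First, a closed subanalytic set is the image of a real analytic manifold under a proper analytic map. Second, an analytic function which is not identically zero on any component becomes, after composition with a proper surjective analytic map, locally a monomial times a unit. Apply the first statement to $\bar S$, discard the components on which $s$ vanishes identically, and apply the second. We obtain a compact manifold $Z$ and an analytic map $\pi:Z\to\bar S$ so that $s\circ\pi$ is locally a monomial times a unit. The image of $\pi$ is closed and contains $S$, so it equals $\bar S$. Note that $\bar S\setminus S\subset\{s=0\}$. Set $f:=y\circ\pi$ on the dense open set where $s\circ\pi\ne0$.

Near a point of $Z$, choose coordinates $w$ and a closed complex polydisc $\{|w_l|\le\delta\}$ near which $\pi$ is holomorphic and $s\circ\pi$ equals $w^\beta$ times a nowhere vanishing function. The quotient
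$$f_I^b=(q_I^b\circ\pi)/(s\circ\pi)^{2|I|}$$
is bounded at real points. Hence the numerator vanishes to order at least $2|I|\beta_l$ along each hyperplane $w_l=0$, and $f_I^b$ is holomorphic on the whole polydisc. Its maximum modulus is attained on the torus where all $|w_l|=\delta$. On this torus $|s\circ\pi|\ge\varepsilon>0$ and the components of $\pi$ are bounded by some $K\ge1$. Neither constant depends on $I$. Thus
$$|f_I^b|\le\varepsilon^{-2|I|}K^{\deg q_I^b}\|q_I^b\|\,.$$
Assertion (1) follows from Equation (\ref{eqn-4.a}) and the compactness of $Z$.

The set $f(Z)$ is the closure of $y(S)$, so it consists of zeros of $\mathcal I$. On a component of a frame bundle which satisfies Equation (\ref{eqn-3.b}), the set where $s\ne0$ is dense by analyticity. Hence all the jets of that component lie in $f(Z)$. This proves Assertion (2). A finite projection of $f(Z)$ is the closure of the image of $S$ under a rational map, which proves Assertion (3).
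\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.2}]
The tensor $\nabla^jR$ has $m^{j+4}$ components, so Assertion (1) follows from Lemma \ref{lem-4.1}. The same estimate holds at every $y\in f(Z)$.

Given $y\in f(Z)$, use its coordinates as the components of tensors $\nabla^jR$. For $x\in\mathbb C^m$, define a matrix $J_x(t)$ by
$$J_x(t)_{pq}:=\sum_{j\ge0}\frac{t^j}{j!}\nabla^jR(e_p,x,x,e_q;x,...,x)\,.$$
Let $A_x''+J_xA_x=0$ with $A_x(0)=0$ and $A_x'(0)=\operatorname{id}$, and set
$$g_y(x):=A_x(1)^TA_x(1)\,.$$
By Assertion (1), there is $r>0$, independent of $y$, so that $g_y$ is holomorphic for $|x|<r$ and is positive definite at the real points of this ball. If $y\in Y$, the Jacobi equation shows that $g_y$ is the original metric in normal coordinates. Equation (\ref{eqn-1.a}) persists on the ball by analyticity. This proves Assertion (2).

The Taylor coefficients of $g_y$ are polynomials in $y$. Consider the statements that the jet of $g_y$ at the origin is $y$ and that $g_y$ satisfies Equation (\ref{eqn-1.a}) to infinite order there. They are polynomial identities in $y$ which hold on $Y$. They therefore belong to $\mathcal I$ and hold on $f(Z)$. We conclude that
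$$Y=f(Z)\,.$$

By a theorem of Frisch \cite{F67}, the analytic functions on a compact real analytic manifold form a Noetherian ring. Thus the decreasing sequence of sets
$$\{(z,z')\in Z\times Z:f_I^b(z)=f_I^b(z')\text{ for all $b$ and all }|I|\le j\}$$
is constant for $j\ge k-1$, for some $k\ge1$. Since $\nabla^{k-1}u$ is determined by $\nabla^{k-1}R$ and $\nabla^kR$, two jets in $Y$ which have the same $R,...,\nabla^kR$ are equal. The corresponding metrics then agree in normal coordinates. This proves Assertion (3).

The $O(m)$-invariant polynomials in $(R,...,\nabla^kR)$ are scalar Weyl invariants. They form a finitely generated algebra and, as $O(m)$ is compact, they separate orbits. By Assertion (3), a set of generators determines the germ. The set of their values is compact and semi-algebraic by Lemma \ref{lem-4.1} (3).

The Einstein, curvature homogeneous, and harmonic germs are each cut out of $Y$ by a family of polynomial equations. In the second case, these say that all derivatives of the invariant polynomials in $R$ vanish. In the third, they say that the Taylor series of $\det g_y$ is radial, and they include all the $E_i$ derivatives of this condition. By Frisch's theorem, finitely many of the equations suffice. Finally, an analytic germ is K\"ahler precisely when some orthogonal complex structure $J$ on the tangent space commutes with the holonomy algebra, which is generated by the endomorphisms obtained from the $\nabla^jR$. In this case we apply Frisch's theorem on $Z\times\{J\}$ and then project. This proves Assertion (4).
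\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.3}]
A curvature homogeneous manifold has constant $|R|$, $|\rho|$, and $\tau$. If it is Einstein or K\"ahler and is not flat, then it belongs to $\mathcal E_{m,2}$ after scaling. A local isometry between complete simply connected analytic manifolds extends to a global one, so Assertion (1) follows from Theorem \ref{thm-1.2} (3). The sets in Assertion (2) are the cones over projections of compact semi-algebraic sets by Theorem \ref{thm-1.2} (4).
\end{proof}

\section{Harmonic manifolds}\label{sect-5}

Let $\mathcal M$ be harmonic. Then $\mathcal M$ is Einstein, $|R|$ is constant, and the volume density is the same function at every point; see \cite[Chapter 6]{B78}. The flat case is trivial, so we assume that $\mathcal M\in\mathcal E_{m,0}$. We shall build the complete manifold from the tangent space at a point. The picture is that of the Allamigeon--Warner theorem and of the great sphere fibrations of a Blaschke manifold \cite{B78,GWY83}. Those results start from a complete manifold, so we must establish the picture without one.

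Let $B$ be a small ball about $P\in M$ and let $w\in TB$. By Theorem \ref{thm-1.2} (2), the geodesic with initial velocity $w$ can be continued to time $1$ through a finite chain of analytic balls, in which consecutive balls are identified near a point of the geodesic. The same chain serves for all $w'$ near $w$. Let $\Phi(w')$ be the endpoint in the last ball and let
$$\nu(w'):=\tfrac d{dt}\Phi(tw')\big|_{t=1}$$
be the terminal velocity. We call $\Phi$, or its composite with a local isometry, an {\it endpoint map}. It is an analytic submersion, because a Jacobi field can take any prescribed terminal value.

The curvature jets in a parallel frame are analytic along the geodesic. They consequently agree for any two chains, and the two chains are isometric along the geodesic. Thus {\it any two endpoint maps differ locally by an isometry}, which is unique because endpoint maps are open.

All the balls are harmonic by analyticity. Let $A(t)$ be the normal Jacobi tensor with $A(0)=0$ and $A'(0)=\operatorname{id}$ along a unit speed geodesic in a chain. The function $\theta(t):=\det A(t)$ is analytic. It is independent of the geodesic for small $t$, and therefore for all $t$.

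Suppose that $\theta$ has a first positive zero $L$, and let $\mu\ge1$ be its order. Then $\dim\ker A(L)=\mu$ along every geodesic. Set
$$\Omega:=\{w\in TB:|w|=L\}\qquad\text{and}\qquad\Omega_Q:=\Omega\cap T_QB\,.$$
The restriction of an endpoint map to $\Omega_Q$ has constant rank $m-1-\mu$. Its fibers define an analytic foliation of $\Omega_Q$ of dimension $\mu$, and its image is locally a submanifold $\Sigma$ of codimension $\mu+1$. By the Gauss lemma, $\nu$ is normal to $\Sigma$. A Jacobi field which vanishes together with its derivative is zero. Hence $\nu$ is a local diffeomorphism from $\Omega_Q$ to the bundle of normal vectors to $\Sigma$ of length $L$.

\begin{lemma}\label{lem-5.1} Let $F$ be the leaf through $w\in\Omega_Q$.
\begin{enumerate}
\item $F$ is a great $\mu$-sphere, and the foliation of $\Omega$ by such leaves is a product near $F$.
\item The germ at $w$ of an endpoint map $\Phi$ extends to an endpoint map on a neighborhood of $F$ in $TB$.
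\item For this extension, $\nu$ is a diffeomorphism from $F$ onto the sphere $F'$ of normal vectors to $\Sigma$ of length $L$ at $Q':=\Phi(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w'\in F$ be close to $w$. Run the chain backwards. The geodesic from $Q'$ with initial velocity $-\nu(w')$ ends at $Q$ with velocity $-w'$. Apply the preceding discussion with $Q'$ as base point. It shows that all these vectors $-w'$ are normal at $Q$ to one submanifold of codimension $\mu+1$. So a neighborhood of $w$ in $F$ is open in a great $\mu$-sphere. By analyticity, the foliation is tangent to the whole of this sphere, which is therefore the leaf.

The leaves depend analytically on their base points in $\Omega$. After trivializing $TB$ by an orthonormal frame, project orthogonally to the span of $F$ and then radially to $F$. This restricts to a diffeomorphism on each nearby leaf, and so gives a product structure. This proves Assertion (1).

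Endpoint maps are locally constant on $F$ and differ locally by isometries. Hence the germ of $\Phi$ can be continued along any path in $F$, keeping the value $Q'$. Continuation around a loop based at $w$ gives $\psi\circ\Phi$, where $\psi$ is the germ of an isometry fixing $Q'$. Let $w'\in\Omega$ be close to $w$, with a possibly different base point in $B$. By Assertion (1), there is a nearby loop based at $w'$ inside the leaf through $w'$. The continued map is constant along that loop, so
$$\psi(\Phi(w'))=\Phi(w')\,.$$
The restriction of $\Phi$ to $\Omega$ is a submersion: normal Jacobi fields supply the directions perpendicular to the geodesic, and sliding $w$ along the geodesic supplies the remaining one. Thus $\psi=\operatorname{id}$. The continuation is single valued along the compact set $F$, which proves Assertion (2).

By Assertion (1), $\Phi|_{\Omega_Q}$ factors near $F$ through an immersion of the local space of leaves. We may therefore take $\Sigma$ to be the image of a small saturated neighborhood of $F$. Then $\nu:F\to F'$ is an analytic local diffeomorphism of spheres, and so it is onto.

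Now take $Q'$ as base point. The reversed endpoint map is constant on an open subset of the great sphere $F'=-F'$, so $F'$ is a leaf. By Assertion (2), the reversed terminal velocity $\nu'$ is defined and analytic on all of $F'$. We have $\nu'(-\nu(w'))=-w'$ for $w'\in F$ near $w$, and hence for all $w'\in F$. Thus $\nu$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.4}]
The pull-backs of the metrics under the endpoint maps agree on overlaps. They define an analytic symmetric tensor $\hat g$ on $T_PM$ which equals $\exp_P^*g$ near $0$. It is positive definite at $w\ne0$ exactly when $\theta(|w|)\ne0$.

Suppose first that $\theta$ has no positive zero. Then $\hat{\mathcal M}:=(T_PM,\hat g)$ is a harmonic Riemannian manifold. The straight lines through $0$ are geodesics defined for all time, so $\hat{\mathcal M}$ is complete by the Hopf--Rinow theorem.

Suppose next that $\theta$ has a first positive zero $L$. Let $\hat M$ be the compact Hausdorff space obtained from the closed ball of radius $L$ in $T_PM$ by collapsing each leaf in $\Omega_P$ to a point. Its open ball carries the metric $\hat g$. Let $F$ be a leaf and choose $\Phi$ as in Lemma \ref{lem-5.1}. That Lemma shows that $\nu$ maps a small saturated neighborhood of $F$ in $\Omega_P$ diffeomorphically onto the normal sphere bundle of $\Sigma$. For $w$ in this neighborhood and for small $t\ge0$,
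$$\Phi((1-t)w)=\exp_{\Phi(w)}(-t\,\nu(w))\,.$$
Therefore $\Phi$ induces a homeomorphism from a neighborhood of the point $[F]$ in $\hat M$ onto a tubular neighborhood of $\Sigma$. It is an isometry where $t>0$.

Suppose two such charts contain a point $[F_1]$. They differ by an isometry near one point of $F_1$. Both are constant on the connected set $F_1$, so by analyticity they differ by the same isometry near all of $F_1$. Thus the charts make $\hat M$ a compact analytic harmonic manifold $\hat{\mathcal M}$. It is simply connected, since it is the union of an open ball and a closed submanifold of codimension $\mu+1\ge2$.

In both cases a neighborhood of $P$ is isometric to an open subset of $\hat{\mathcal M}$. This proves Assertion (1).

In the second case, $\hat{\mathcal M}$ is a compact symmetric space of rank one by Theorem \ref{thm-1.1} (4). In the first case, $\hat{\mathcal M}$ is complete and simply connected and has no conjugate points, so every geodesic is a line. If $\tau\ge0$, then $\rho\ge0$, and the splitting theorem \cite{CG71} shows that $\hat{\mathcal M}$ is Euclidean. This proves Assertion (2).
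\end{proof}

\section{An inhomogeneous example}\label{sect-6}

Let $\mathbb H$ be the upper half plane with its metric $g_{\mathbb H}$ of curvature $-1$. We use the square root isometry $\mathbb H\to\mathbb H\times\mathbb H$ of Mok \cite{Mok12}, whose components are
$$\phi_1(z):=\sqrt z\qquad\text{and}\qquad\phi_2(z):=\sqrt{-1}\,\sqrt z\,.$$
If $\vartheta:=\arg z$, then $\phi_l^*g_{\mathbb H}=e_l\,g_{\mathbb H}$, where
\begin{equation}\label{eqn-6.a}
e_1=\cos^2\tfrac\vartheta2,\qquad e_2=\sin^2\tfrac\vartheta2,\qquad e_1+e_2=1,\qquad|de_l|^2=4e_1^2e_2^2\,.
\end{equation}
Let $c^2=\frac38$. On $\mathbb H\times\mathbb R\times\mathbb R^4$, set
$$g:=g_{\mathbb H}+dt^2+h,\qquad h:=e^{2ct}\sum_{l=1}^2\frac{|dx_l+\phi_l(z)\,dy_l|^2}{\operatorname{Im}\phi_l(z)}\,.$$
The base $\mathbb H\times\mathbb R$ is complete and $h$ is invariant under translations of $\mathbb R^4$, so $g$ is complete.

\begin{proof}[Proof of Theorem \ref{thm-1.5}]
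For $X$ tangent to the base, let $S_X:=\frac12h^{-1}X(h)$. Let $DS$ be the covariant derivative of $S$, formed with the metric connection $D_X:=X+S_X$ on the vertical bundle. Let $\{X_1,X_2\}$ be an orthonormal frame on $\mathbb H$, let $X_0:=\partial_t$, and write $S_i:=S_{X_i}$. The curvature components with an odd number of vertical arguments vanish. Those with none are the components of the base. For horizontal $X,Y$ and vertical $U,V,W$, the others are given by
\begin{equation}\label{eqn-6.b}
\begin{aligned}
\mathcal R(X,Y)U&=-[S_X,S_Y]U,\\
\mathcal R(U,X)Y&=-\{DS(X,Y)+S_YS_X\}U,\\
\mathcal R(U,V)W&=\textstyle\sum_i\{h(S_iU,W)S_iV-h(S_iV,W)S_iU\}\,.
\end{aligned}
\end{equation}

Here $S_0=c\cdot\operatorname{id}$, and $DS(X,Y)=0$ if either argument is $X_0$. On the $l^{\text{th}}$ copy of $\mathbb R^2$, the restriction of $S$ to $T\mathbb H$ is $d\phi_l$ under the identification $\mathbb H=SL_2(\mathbb R)/SO(2)$, and $DS$ is $\nabla d\phi_l$. Thus on this copy $S_1$ and $S_2$ are trace free, symmetric, and anticommuting, with $S_1^2=S_2^2=\frac14e_l$. The endomorphisms $DS(X_i,X_j)$ are trace free and symmetric. As $\phi_l$ is holomorphic, we have on this copy
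$$\textstyle\sum_iDS(X_i,X_i)=0\qquad\text{and}\qquad|DS|^2=\tfrac12|\nabla d\phi_l|^2=\dfrac{|de_l|^2}{2e_l}\,.$$

Taking traces in Equation (\ref{eqn-6.b}) shows that $\rho$ is block diagonal. Its eigenvalue on $T\mathbb H$ is $-1-\frac12(e_1+e_2)$, and its eigenvalue on $\partial_t$ and on $\mathbb R^4$ is $-4c^2$. Hence $\rho=-\frac32g$.

Equation (\ref{eqn-6.b}) also yields
\begin{align*}
|R|^2=4+\textstyle\sum_{i,j}\big\{&2\,|[S_i,S_j]|^2+4\,|DS(X_i,X_j)+S_jS_i|^2\\
&+2(\operatorname{Tr}S_iS_j)^2-2\operatorname{Tr}(S_iS_jS_iS_j)\big\}\,.
\end{align*}
The terms with $i=0$ or $j=0$, and the terms $(\operatorname{Tr}S_iS_j)^2$, are constant because $e_1+e_2=1$. For $i,j\in\{1,2\}$, the product $S_jS_i$ is scalar or skew on each block, so it is orthogonal to $DS(X_i,X_j)$. Summing over these indices gives
\begin{align*}
&\textstyle\sum|[S_i,S_j]|^2=e_1^2+e_2^2,&&\textstyle\sum|S_jS_i|^2=\frac12(e_1^2+e_2^2),\\
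&\textstyle\sum\operatorname{Tr}(S_iS_jS_iS_j)=0,&&|DS|^2=2e_1e_2\,,
\end{align*}
where the last equality uses Equation (\ref{eqn-6.a}). These terms contribute $4(e_1^2+e_2^2)+8e_1e_2=4$. Thus $|R|$ is constant.

Finally, the unit bivectors of $\mathbb H$ and of the two copies of $\mathbb R^2$ span a subspace which is invariant under the curvature operator on $\Lambda^2$. With suitable orientations, the operator is given there by
$$\begin{pmatrix}-1&\frac12e_1&\frac12e_2\\ \frac12e_1&\frac12e_1-c^2&0\\ \frac12e_2&0&\frac12e_2-c^2\end{pmatrix}.$$
The trace of the square of this matrix is a constant plus $\frac34(e_1^2+e_2^2)$. It therefore takes infinitely many values on every open set. This would be impossible if the curvature operator had constant eigenvalues on some open set. Hence no open subset is curvature homogeneous.
\end{proof}

\end{document}
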